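# Foliations invariant under cohomologically hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cantat and Favre proved that a birational surface map with exponential degree growth which preserves a foliation is a quotient of an affine map of a torus. We prove the corresponding theorem in every dimension and codimension, for invertible and non-invertible maps. If a cohomologically hyperbolic rational map preserves a foliation of positive codimension without rational first integral, then it has a Lattès factor. In codimension one, the foliation is pulled back from a linear foliation on this factor. This proves the conjecture of Lo Bianco, Pereira, Rousseau and Touzet for these maps. A main step is a new algebraicity criterion. It proves the Ekedahl–Shepherd-Barron–Taylor conjecture, in any rank, for invariant foliations and for foliations with generically nef tangent sheaf.

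## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n\ge1$, let $H$ be very ample, and let $f:X\dashrightarrow X$ be a dominant rational map. Put
$$d_i(k)=\big((f^{k*}H)^i\cdot H^{n-i}\big),\qquad \lambda_i(f)=\lim_{k\to\infty}d_i(k)^{1/k},$$
with intersections computed on the graph of $f^k$. The map is *cohomologically hyperbolic*, or *hyperbolic* for short, if one $\lambda_q$ is strictly larger than all the others. Examples are polarized endomorphisms and regular polynomial automorphisms of $\mathbb C^n$. For birational surface maps, hyperbolicity means exponential degree growth.

Let $G$ be a semi-abelian variety of positive dimension. An *affine map* of $G$ is an isogeny followed by a translation. Let $\Gamma$ be a finite group of affine automorphisms. A self-map of $G/\Gamma$ induced by an affine map is a *Lattès map*. A foliation on $G/\Gamma$ is *linear* if its pull-back to $G$ is invariant under translations.

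### Previous results

Brunella [Br] showed that Hénon maps preserve no algebraic foliation. Cantat and Favre [CF, Corollaire 1.3] showed that a hyperbolic birational surface map preserving a foliation is birationally a Lattès map, and that the foliation is linear. Favre and Pereira [FP] treated non-invertible surface maps. These proofs rely on the birational geometry of foliated surfaces.

In higher dimension, Lo Bianco, Pereira, Rousseau and Touzet [LPRT, §1.5] conjectured the following. If $f$ preserves a codimension one foliation and no iterate fixes the general leaf, then the foliation is defined by a closed rational $1$-form on a generically finite cover. They proved this in three cases:

- the foliation is already known to be transversely projective;
- general orbit closures have dimension at most two;
- $f$ is a non-invertible morphism and $\operatorname{Pic}X=\mathbb Z$.

We know of no general result in higher codimension.

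### New results

**Theorem A.** *Let $f$ be hyperbolic, and let $\mathcal F\ne T_X$ be an invariant foliation with no non-constant rational first integral. Then there exist a Lattès map $\bar g$ on some $G/\Gamma$, a dominant rational map $\pi:X\dashrightarrow G/\Gamma$ with irreducible general fibre, and a linear foliation $\mathcal L$ of positive codimension, such that*
$$\pi\circ f=\bar g\circ\pi\qquad\text{and}\qquad\mathcal F\subset\pi^*\mathcal L .$$
*If $\mathcal F$ is maximal among invariant foliations different from $T_X$, for example if it has codimension one, one can take $\mathcal F=\pi^*\mathcal L$.*

Nothing is assumed about the singularities of $\mathcal F$ or the indeterminacies of $f$.

**Corollary 1.** *Let $f$ be hyperbolic.*

1. *An invariant codimension one foliation has a rational first integral, or is the pull-back of a linear foliation on a Lattès factor. In particular the conjecture of [LPRT] holds for $f$.*
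2. *Suppose $f$ preserves no fibration over a base of dimension strictly between $0$ and $n$. If $f$ preserves a foliation of rank strictly between $0$ and $n$, then $f$ is birationally conjugate to a Lattès map and the foliation is linear. This applies to every birational map of a threefold with $\lambda_1\neq\lambda_2$.*
3. *If $f$ is a polynomial automorphism of $\mathbb C^n$, it preserves no codimension one foliation. Every invariant foliation of positive codimension has a non-constant rational first integral.*

Ekedahl, Shepherd-Barron and Taylor [ESBT] conjectured that a foliation which is $p$-closed for almost all $p$ is algebraically integrable. This is open even on surfaces. Bost [Bo] proved it over number fields when the leaves satisfy a Liouville condition. In codimension one it is known for canonical foliations with numerically trivial canonical class [Dr, DO]. Liu [Li] recently treated further codimension one cases, including transversely affine foliations. We prove two cases in arbitrary rank.

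**Theorem B.** *A foliation which is invariant under a hyperbolic map and $p$-closed for almost all $p$ is algebraically integrable.*

**Theorem C.** *Let $\mathcal F$ be a foliation on a normal complex projective variety with an ample divisor $H$. Suppose every torsion-free quotient of $T_{\mathcal F}$ has non-negative $H$-degree, as happens if $T_{\mathcal F}$ is semistable of degree zero. If $\mathcal F$ is $p$-closed for almost all $p$, it is algebraically integrable.*

Theorem C is the boundary case of the algebraicity theorem of Bogomolov–McQuillan [BM] and Bost, which requires strictly positive degrees. We also need a result on linear differential equations.

**Theorem D.** *Let $f$ be hyperbolic, and let $\nabla$ be a flat connection over $\mathbb C(X)$ with $f^*\nabla\simeq\nabla$. Over a finite extension of $\mathbb C(X)$, it is an iterated extension of trivial connections.*

Our arguments do not settle the conjecture of [LPRT] for non-hyperbolic maps.

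### Method

In §3 we prove that degrees of rational functions behave hyperbolically under $f$. The inequality is in the spirit of Xie's recursive inequalities [Xi]. Its proof was suggested by the exchange property of Lorentzian polynomials [BH]. It implies that invariant objects modulo $p$ have bounded degree, and therefore lift to characteristic zero (§4). Lifting bounded objects is a strategy of Loray, Pereira and Touzet [LPT].

A maximal invariant foliation which is not $p$-closed is defined modulo $p$ by closed forms, by a construction from [CLLPT, MP]. The $p$-closed case is excluded by the criterion of §5. That criterion belongs to the tradition of [CC, Bo], and its $p$-adic estimate is the usual one. Its archimedean estimate uses a Plücker-type bound on osculating spaces and requires no uniformization of the leaves.

## 2. Conventions and quoted results

Write $K=\mathbb C(X)$ and $\sigma=f^*:K\to K$. A foliation is a $K$-subspace $\mathcal F\subset\operatorname{Der}_{\mathbb C}K$ closed under brackets. It is *invariant* if its conormal space $\mathcal N\subset\Omega_K$ satisfies $f^*\mathcal N\subset\mathcal N$. Its field of first integrals is $K^{\mathcal F}$. It is *algebraically integrable* if $\operatorname{trdeg}(K/K^{\mathcal F})=\operatorname{rank}\mathcal F$.

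If $\mathcal F$ has rank $d$, choose $x_1,\dots,x_d\in K$ whose differentials restrict to a basis of $\mathcal F^*$. The dual basis $\partial_1,\dots,\partial_d$ of $\mathcal F$ consists of commuting derivations. We call it a *frame*.

Any finite set of data is defined over a finitely generated ring $R\subset\mathbb C$, which we localize freely. For a maximal ideal $\mathfrak p$ of residue characteristic $p$, let $k_{\mathfrak p}$ be an algebraic closure of $R/\mathfrak p$. Let $K_{\mathfrak p}$ be the function field of the reduction of $X$ over $k_{\mathfrak p}$. We arrange that these reductions are smooth and irreducible, and that $f$ remains dominant and separable.

A foliation is *$p$-closed for almost all $p$* if its reduction is stable under $p$-th powers for all $\mathfrak p$ in a dense open subset of $\operatorname{Spec}R$. Since $\partial_i^px_j=0$, this means $\partial_i^p=0$ on $K_{\mathfrak p}$.

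Besides standard facts, we use three theorems.

**(Q1) Product formula [DN].** If a dominant rational map $\pi$ satisfies $\pi f=g\pi$, then
$$\lambda_i(f)=\max_j\lambda_j(g)\,\lambda_{i-j}(f|\pi),$$
where the $\lambda_j(f|\pi)$ are the relative dynamical degrees. Thus a generically finite $\pi$ preserves dynamical degrees. If $f$ is hyperbolic, each of the sequences $\lambda_j(g)$ and $\lambda_j(f|\pi)$ attains its maximum only once.

**(Q2) Kawamata [Ka, Theorems 26–27].** A finite surjective morphism from a normal variety of logarithmic Kodaira dimension zero to a semi-abelian variety is étale.

**(Q3) Bitoun [Bi].** For a nonzero holonomic $\mathcal D$-module spread out over $R$, the $p$-support is Lagrangian for all $\mathfrak p$ in a dense open set. For a flat connection, this says that the eigenvalues of the $p$-curvature, which are multivalued $1$-forms on the Frobenius twist, are closed.

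## 3. Hyperbolicity of degrees

In this section the ground field is algebraically closed of any characteristic. For $z\in K^\nu\setminus\{0\}$ put
$$h(z)=-\sum_Z (Z\cdot H^{n-1})\min_i\operatorname{ord}_Z z_i=\big(z^*\mathcal O(1)\cdot H^{n-1}\big),$$
where $Z$ runs over the prime divisors of $X$. This depends only on the line $Kz$. It is non-negative, and vanishes exactly when the map $z:X\dashrightarrow\mathbb P^{\nu-1}$ is constant. The height of a subspace is that of its Plücker vector. We need two facts.

**(H1)** For $A\in\mathrm{GL}_\nu(K)$, the difference $|h(Az)-h(z)|$ is bounded in terms of the degrees of the polar divisors of the entries of $A^{\pm1}$. It is zero if $A$ is constant.

**(H2)** On a normal model where $z$ is a morphism, $h(z)H-z^*\mathcal O(1)$ is linearly equivalent to an effective divisor.

The first is immediate. For the second, a member of the linear system of $z$ on $X$ has degree $h(z)$. Each of its components lies in a hypersurface of the same degree as that component and not containing $X$, namely a general cone. So the member is bounded above by a divisor in $|h(z)H|$, and we pull back this inequality.

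**Lemma 2.** *On an $n$-dimensional projective variety, fix a product $\Xi$ of $n-2$ nef classes and write $(AB)=(A\cdot B\cdot\Xi)$. For nef classes $A,B,C,E$,*
$$(AB)(CE)\le4\max\{(AC)(BE),\ (AE)(BC)\}.$$

*Proof.* Apply the Hodge index inequality to $aA+a^{-1}B$ and $bC+b^{-1}E$, with $a,b>0$. It gives
$$2\sqrt{(AB)(CE)}\le ab\,(AC)+\tfrac1{ab}(BE)+\tfrac ab(AE)+\tfrac ba(BC).$$
Taking the infimum over the independent parameters $ab$ and $a/b$ gives
$$\sqrt{(AB)(CE)}\le\sqrt{(AC)(BE)}+\sqrt{(AE)(BC)}.\qquad\square$$

**Proposition 3.** *Let $1\le q\le n$ and $r=n-q$, and set $d_{n+1}=0$. For all $k\ge1$ and all $z$,*
$$h(\sigma^kz)\le\varepsilon_k\max\{h(z),\,h(\sigma^{2k}z)\},\qquad 
\varepsilon_k=4^{qr+n}\,\frac{d_q(k)\max\{d_{q-1}(k),d_{q+1}(k)\}}{d_q(2k)} .$$
*If $\lambda_q$ is strictly larger than the other dynamical degrees, then $\varepsilon_k\to0$.*

*Proof.* On a suitable normal model, consider the nef classes
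$$Q=H,\qquad L=f^{k*}H,\qquad P=f^{2k*}H,\qquad \Lambda=(\sigma^{2k}z)^*\mathcal O(1).$$
The first three are big. Define
$$a(i,j)=(P^iQ^jL^{n-i-j})>0,\qquad u(i,j)=\frac{(\Lambda P^iQ^jL^{n-1-i-j})}{a(i,j)} .$$
The projection formula gives $u(0,0)=h(\sigma^kz)/(H^n)$. By (H2), the classes $h(z)P-\Lambda$ and $h(\sigma^{2k}z)Q-\Lambda$ are effective. Hence
$$u(0,r)\le h(\sigma^{2k}z)\frac{d_{q-1}(k)}{d_q(k)},\qquad u(q,0)\le h(z)\frac{d_{q+1}(k)}{d_q(k)}\quad(\text{if }r\geq1).\tag{1}$$
If $r=0$, the first inequality proves the claim, because $d_n(k)^2=(H^n)d_n(2k)$.

Assume $r\ge1$. For $i+j\le n-2$, put
$$\kappa(i,j)=4\,\frac{a(i+1,j)\,a(i,j+1)}{a(i,j)\,a(i+1,j+1)} .$$
Take $\Xi=P^iQ^jL^{n-2-i-j}$. Lemma 2, applied to $(\Lambda L)(PQ)$, gives
$$u(i,j)\le\kappa(i,j)\max\{u(i+1,j),u(i,j+1)\}.$$
Applied to $(PQ)(LL)$, it gives $\kappa(i,j)\ge1$. Applied to $(\Lambda P)(LL)$ and $(\Lambda Q)(LL)$, it shows that $u(i+1,j)$ and $u(i,j+1)$ are at most $4u(i,j)$.

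Start at $(0,0)$ and repeatedly move to whichever of $(i+1,j)$ and $(i,j+1)$ has the larger value of $u$. Stop when $i=q$ or $j=r$. The inequalities above give
$$u(0,0)\le4^n\Big(\prod_{i<q,\ j<r}\kappa(i,j)\Big)\max\{u(q,0),u(0,r)\}.$$
The product telescopes to
$$4^{qr}\frac{a(q,0)\,a(0,r)}{a(0,0)\,a(q,r)}=4^{qr}\frac{d_q(k)^2}{(H^n)\,d_q(2k)}.$$
Together with (1), this proves the inequality. Finally, $\varepsilon_k^{1/k}\to\max(\lambda_{q-1},\lambda_{q+1})/\lambda_q$. $\square$

## 4. Rigidity and lifting

In this section $f$ is hyperbolic. A *$\sigma$-module* is a space $M=K^\nu$ with a map $\Phi(v)=A\sigma(v)$, where $A\in\mathrm{GL}_\nu(K)$. An example is $(\Omega_K,f^*)$. Tensor operations preserve $\sigma$-modules.

A subspace $W$ is *invariant* if $\Phi(W)\subset W$. Its Plücker vector $z$ then satisfies $K\sigma^jz=KA_jz$, for invertible matrices $A_j$ depending only on $A$ and $\dim W$.

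**Lemma 4.** *If $A$ is constant, every invariant subspace is defined over $\mathbb C$. In particular, a finite-dimensional $\sigma$-stable $\mathbb C$-subspace of $K$ containing $1$ equals $\mathbb C$.*

*Proof.* By (H1), $h(\sigma^jz)=h(z)$ for all $j$. Proposition 3 forces $h(z)=0$. For the last assertion, apply this to the line spanned by the vector whose entries form a basis of the subspace. $\square$

Let $\Sigma$ be a Zariski dense set of maximal ideals of $R$. Choose an ultrafilter on $\Sigma$ containing the trace of every dense open set. The ultraproduct of the $k_{\mathfrak p}$ is algebraically closed, contains $R$, and has the cardinality of the continuum. We may therefore identify it with $\mathbb C$ as an $R$-algebra.

Then $K$ is a subfield of the ultraproduct of the $K_{\mathfrak p}$, compatibly with $\sigma$ and with differentiation. If the class of a family $(\varphi_{\mathfrak p})$ lies in $K$, we call it the *limit* of the family. Algebraic, differential and difference identities pass to limits. The limit is zero exactly when $\varphi_{\mathfrak p}=0$ for *most* $\mathfrak p$, meaning for all $\mathfrak p$ in some member of the ultrafilter.

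A family whose polar divisors have bounded degree has a limit. To see this, fix a finite linear projection $X\to\mathbb P^n$ and a basis $(e_i)$ of $K$ over $\mathbb C(\mathbb P^n)$, both defined over $R$. The traces $\operatorname{Tr}(\varphi_{\mathfrak p}e_i)$ have polar divisors of bounded degree. So they are quotients of polynomials of bounded degree, and they have limits. These traces are the coordinates of $\varphi_{\mathfrak p}$ in the dual basis.

Call a connection on $M$ *equivariant* if $\nabla\Phi=(f^*\otimes\Phi)\nabla$.

**Proposition 5.** *Let $M$ be a $\sigma$-module defined over $R$. Any family of invariant subspaces of the reductions $M_{\mathfrak p}$, for $\mathfrak p\in\Sigma$, has a limit, which is an invariant subspace of $M$. Likewise, families of $\Phi$-fixed vectors and of equivariant connections have limits.*

*Proof.* The subspaces have the same dimension for most $\mathfrak p$. Fix $k$ with $\varepsilon_k\le1/2$. Spreading out the graphs of $f^k$ and $f^{2k}$ shows that $\varepsilon_k$ is the same for almost all reductions. By (H1) and Proposition 3, the Plücker vectors satisfy
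$$h(z_{\mathfrak p})-C\le\tfrac12\big(h(z_{\mathfrak p})+C\big),$$
with $C$ independent of $\mathfrak p$. Their heights are bounded, so the limit exists.

For a fixed vector $v$, use the line spanned by $(1,v)$ in $K\oplus M$. A connection $d+\alpha$ is equivariant when $\alpha=A(f^*\alpha)A^{-1}-dA\,A^{-1}$. This says that $(1,\alpha)$ is fixed by the $\sigma$-module map
$$(c,\beta)\longmapsto\big(\sigma c,\ A(f^*\beta)A^{-1}-\sigma(c)\,dA\,A^{-1}\big).\qquad\square$$

## 5. An algebraicity criterion

This section involves no dynamics. Let $Y$ be a normal complex projective variety of dimension $n$, with ample divisor $H$ and function field $K$. Define heights as in §3. Let $\mathcal F$ be a foliation of rank $d\ge1$ with frame $\partial_1,\dots,\partial_d$. Assume these data are defined over a finitely generated field $k_0$.

For $s\in K^\nu\setminus\{0\}$ and $I\in\mathbb N^d$, put $s_I=\partial^Is/I!$. The *osculating spaces* of $s$ are
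$$O_j(s)=\sum_{|I|\le j}Ks_I\subset K^\nu .$$
They depend only on $\mathcal F$ and on the line $Ks$.

Order $\mathbb N^d$ by degree and then lexicographically. Let $S$ be the set of $I$ such that $s_I$ is not in the span of the $s_J$ with $J<I$. Differentiating a linear relation shows that $I\notin S$ implies $I+e_i\notin S$. So $S$ is closed under decreasing coordinates. The $s_I$ with $I\in S$ and $|I|\le j$ form a basis of $O_j(s)$. Write $N_j$ for their number. We have
$$|S|=\dim_{K^{\mathcal F}}\big(\text{span of the entries of }s\big).\tag{2}$$
Indeed, the annihilator of all the $s_I$ is stable under the $\partial_i$, so its reduced echelon basis has entries in $K^{\mathcal F}$. It is thus spanned by the $K^{\mathcal F}$-linear relations among the entries of $s$.

For $y=(y_1,\dots,y_n)$, let $y^{[D]}$ be the vector of all monomials of degree at most $D$ in $y$.

**Theorem 6.** *Suppose $\mathcal F$ is $p$-closed for almost all $p$. Suppose that for every $\varepsilon>0$ there are a transcendence basis $y$ of $k_0(Y)/k_0$ and a constant $B$ such that*
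$$h\big(O_j(y^{[D]})\big)\le(BD+\varepsilon j)\dim O_j(y^{[D]})\qquad(j\ge0,\ D\ge1).\tag{3}$$
*Then $\mathcal F$ is algebraically integrable.*

*Proof.* Suppose it is not. We bound the average size of a Wronskian from above and below. Throughout, $C$ denotes constants **independent of $\varepsilon$, $y$ and $D$**.

**Step 1: denominators.** Put $K_0=k_0(Y)$. Choose an affine open subset $\operatorname{Spec}\mathcal A$ of a model of $Y$, smooth over $\mathbb Z$, with fraction field $K_0$ and with $\partial_i\mathcal A\subset\mathcal A$. After shrinking, $p$-closedness puts $\partial_i^p\mathcal A$ in every maximal ideal containing $p$. Since $\mathcal A/p\mathcal A$ is reduced and Jacobson, $\partial_i^p\mathcal A\subset p\mathcal A$ for all $p$.

Fix generators of $\mathcal A$, and let $\mathcal A_l$ consist of the integer polynomials of degree at most $l$ in them. Then $\partial_i\mathcal A_l\subset\mathcal A_{l+c}$ for some $c$. The associated graded ring is finitely generated, so it has $p$-torsion for only finitely many $p$. For every other prime, $p^a\mathcal A\cap\mathcal A_l=p^a\mathcal A_l$.

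Let $\Delta_I$ be $I!$ divided by $\prod p^{\sum_i\lfloor I_i/p\rfloor}$, the product being over these other primes. For such primes $v_p(\Delta_I)\le|I|/(p(p-1))$. For the finitely many exceptions $v_p(\Delta_I)\le|I|/(p-1)$. Hence
$$\Delta_I\,\frac{\partial^I}{I!}\,\mathcal A_l\subset\mathcal A_{l+c|I|},\qquad\log\Delta_I\le C|I|.\tag{4}$$

**Step 2: a measure.** Fix transcendence bases $t=(t_1,\dots,t_a)$ of $k_0/\mathbb Q$ and $u=(u_1,\dots,u_n)$ of $K_0/k_0$. The complex points of a dense open subset of $\operatorname{Spec}(\mathcal A\otimes\mathbb Q)$ form a finite covering of a Zariski open subset of $\mathbb C^{a+n}$. Let $\omega$ denote Fubini–Study forms. Let $\mu$ be the probability measure on this covering proportional to the pull-back of the product of the Fubini–Study measures on $\mathbb C$.

For $\varphi\in K_0^*$, the function $\log|\varphi|$ is integrable, because $\varphi^{\pm1}$ satisfy monic equations over $\mathbb Q(t,u)$. We claim that
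$$\int\log|\varphi|\,d\mu\ge-Cl\qquad(0\ne\varphi\in\mathcal A_l).\tag{5}$$
Choose a nonzero $b\in\mathbb Z[t,u]$ whose product with each generator of $\mathcal A$ is integral over $\mathbb Z[t,u]$. The norm of $b^l\varphi$ is a nonzero integer polynomial. Such a polynomial has non-negative logarithmic average. This follows by induction on the number of variables from $\int_{\mathbb C}\log|\zeta-\zeta_0|\,\omega=\frac12\log(1+|\zeta_0|^2)\geq0$. This proves (5).

For a nonzero vector $z$ with entries in $K_0$, write $|\partial z|_{FS}=\|z\wedge\partial z\|/\|z\|^2$. For almost every $t$, the fibre over $t$ is a union of open subsets of conjugates of $Y$. On each of them,
$$\int\Big|\frac{\partial z}{\partial u_l}\Big|_{FS}^2\bigwedge_j u_j^*\omega\le\int z^*\omega\wedge\bigwedge_{j\ne l}u_j^*\omega\le Ch(z).$$
The last inequality holds because the middle term is an intersection number of nef classes, and each $u_j$ is a quotient of two sections of a fixed multiple of $H$.

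Write $\partial_i=\sum_l a_{il}\,\partial/\partial u_l$ and $\chi=1+\sum|a_{il}|^2$. Then $\log\chi$ is integrable, and
$$\int\chi^{-1}\sum_i|\partial_iz|_{FS}^2\,d\mu\le Ch(z).\tag{6}$$

**Step 3: choice of a scale.** Fix $\varepsilon$, take $y$ as in (3), and let $D\to\infty$. Clear denominators in $y^{[D]}$ to obtain a vector $s$ with entries in $\mathcal A_{O(D)}$ and with $\int\log\|s\|\,d\mu=O(D)$. These implied constants may depend on $y$.

Since $\mathcal F$ is not algebraically integrable, some $d+1$ of the $y_i$ are algebraically independent over $K^{\mathcal F}$. By (2),
$$D^{d+1}/(d+1)!\le|S|\le(D+1)^n .$$
For $m_0=\lceil D^{1+1/(2d)}\rceil$ we have $N_{m_0}\le(m_0+1)^d=O(D^{d+1/2})$. On the other hand, $N_j=|S|$ for $j\ge(D+1)^n$.

Starting from $m_0$, double the index $\lceil n\log_2(D+1)\rceil$ times. If each doubling multiplied $N_j$ by less than $2^{1/(3n)}$, we would get $|S|/N_{m_0}=O(D^{1/3})$, which is false. So for large $D$ there is an even $m\ge m_0$ with $N_m\ge2^{1/(3n)}N_{m/2}$. Put
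$$S'=\{I\in S:|I|\le m\},\qquad\Theta=\sum_{I\in S'}|I|,\qquad W=\bigwedge_{I\in S'}s_I .$$
Then
$$mN_m\le C\Theta,\qquad D=o(m),\qquad DN_m=o(\Theta).\tag{7}$$
Apply (4) and (5) to a nonzero coordinate of $W$. For large $D$ we obtain
$$\int\log\|W\|\,d\mu\ge-C\Theta.\tag{8}$$

**Step 4: second fundamental forms.** Work at a $\mu$-general point. Apply Gram–Schmidt to the ordered family $(s_I)_{I\in S}$. This gives orthonormal vectors $v_I$. Let $\delta_I$ be the distance from $s_I$ to the span of its predecessors. Then $\delta_0=\|s\|$ and $\|W\|=\prod_{I\in S'}\delta_I$.

To each edge $e=(I,I+e_i)$ of $S'$ attach the number
$$x_e=\big((I_i+1)\,\delta_{I+e_i}/\delta_I\big)^2.$$
Differentiation by $\partial_i$, followed by orthogonal projection, defines a linear map $O_j\to O_j^\perp$. Its Hilbert–Schmidt norm is $|\partial_iO_j|_{FS}$, computed in the Plücker embedding.

Let $|I|=j$. The matrix entry of this map from $v_I$ to $v_{I+e_i}$ has modulus $\sqrt{x_e}$. This is because $\partial_is_I=(I_i+1)s_{I+e_i}$, and $J<I$ implies $J+e_i<I+e_i$. Consequently
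$$\sum_ex_e\le\mathcal E:=\sum_{j<m}\sum_i|\partial_iO_j|_{FS}^2 .$$
By (3), (6) and (7), for large $D$,
$$\int\chi^{-1}\mathcal E\,d\mu\le CmN_m(BD+\varepsilon m)\le C\varepsilon m\Theta.\tag{9}$$

**Step 5: averaging over paths.** Every increasing lattice path from $0$ to $I\in S'$ stays in $S'$. The product of the $x_e$ along it is $(I!\,\delta_I/\delta_0)^2$.

For each $I\in S'$, choose such a path uniformly at random. Let $w_e$ be the expected total number of these paths using $e$. Then $\sum_e w_e=\Theta$, and concavity of the logarithm gives
$$2\sum_{I\in S'}\log\frac{I!\,\delta_I}{\delta_0}=\sum_ew_e\log x_e\le\Theta\log\frac{\mathcal E}{\Theta}+\sum_ew_e\log w_e.\tag{10}$$

Let $e$ end at $J$, with $|J|=b\ge1$. If $|I|=a\ge b$, the path to $I$ passes through $J$ with probability $\prod_i\binom{I_i}{J_i}\big/\binom ab$. The sum of these probabilities over all $I\in\mathbb N^d$ of degree $a\le m$ is
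$$\binom{a+d-1}{b+d-1}\Big/\binom ab=\prod_{l=1}^{d-1}\frac{a+l}{b+l}\le\Big(\frac mb\Big)^{d-1}.$$
Hence $w_e\le m(m/b)^{d-1}$. Since $\sum_{b=1}^m\log(m/b)\le m$, we get
$$\sum_ew_e\log w_e\le\sum_{I\in S'}\sum_{b=1}^{|I|}\Big(\log m+(d-1)\log\frac mb\Big)\le\Theta\log m+(d-1)mN_m .$$
The same estimate, with $I!\ge d^{-|I|}\,|I|!$, gives
$$\sum_{I\in S'}\log I!\ge\Theta\log m-mN_m-\Theta\log d .$$
Substituting in (10) and using (7),
$$2\log\|W\|\le2N_m\log\|s\|+\Theta\log\frac{\mathcal E}{m\Theta}+C\Theta .$$

Integrate this inequality. Jensen's inequality, (9) and (7) give, for large $D$,
$$2\int\log\|W\|\,d\mu\le\Theta(\log\varepsilon+C).$$
For small $\varepsilon$ this contradicts (8). $\square$

**Proof of Theorem C.** Take any transcendence basis $y$ and put $s=y^{[D]}$, so that $h(s)=Dh(1,y)$. Let $\mathcal O_j\subset\mathcal O_Y^\nu$ be the saturated subsheaf with generic fibre $O_j(s)$. Its degree is $-h(O_j(s))$.

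Differentiation induces generically surjective linear maps
$$\operatorname{Sym}^jT_{\mathcal F}\otimes\mathcal O_0\longrightarrow\mathcal O_j/\mathcal O_{j-1}.$$
In characteristic zero, $\mu_{\min}(T_{\mathcal F})\ge0$ implies $\mu_{\min}(\operatorname{Sym}^jT_{\mathcal F})\ge0$. So each $\mathcal O_j/\mathcal O_{j-1}$ has slope at least $-h(s)$. Therefore $h(O_j(s))\le N_jh(s)$, and (3) holds for every $\varepsilon$. $\square$

## 6. Invariant $p$-closed foliations

Return to a hyperbolic map $f$, with $K=\mathbb C(X)$. To treat connections as well, we allow extra linear variables $w=(w_1,\dots,w_r)$. Extend $\sigma$ to $K(w)$ by $\sigma(w)=Aw$, with $A\in\mathrm{GL}_r(K)$. The case $r=0$ of the next statement is Theorem B.

**Proposition 7.** *Let $\mathcal F$ be a $\sigma$-invariant foliation on $Y=X\times\mathbb P^r$, with a frame that preserves $K$ and $\sum_l Kw_l$. If $\mathcal F$ is $p$-closed for almost all $p$, it is algebraically integrable.*

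*Proof.* We verify (3). For a nonzero vector $z$ with entries in $K[w]$, let $\hat h(z)$ be the height on $X$ of the vector of all its coefficients. Equivalently, $\hat h$ is defined by the formula of §3 using the Gauss extensions of the valuations $\operatorname{ord}_Z$.

For a line over $K(w)$, choose a generator $z$ with coprime polynomial entries. Put $h_1=\hat h(z)$ and $h_2=\deg_wz$. By Gauss's lemma, any other polynomial generator has $\hat h\ge h_1$ and degree at least $h_2$. The entries of $z$ are sections of $\mathcal O_X(E)\boxtimes\mathcal O(h_2)$, for a divisor $E$ of degree $h_1$. So the height on $Y$ satisfies
$$h_Y\le C_1(h_1+h_2).\tag{11}$$

The vector $\sigma^iz$ is obtained by applying $\sigma^i$ to the coefficients and then making an invertible linear substitution in $w$. Both operations preserve coprimality. The substitution changes $\hat h$ by at most a constant, depending on $i$, times $h_2$. Proposition 3 therefore gives
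$$h_1(\sigma^kz)\le\varepsilon_k\max\{h_1(z),h_1(\sigma^{2k}z)\}+B_k'\,h_2(z).\tag{12}$$

Next, there is a constant $C_0$ such that **every** nonzero polynomial vector $s$ satisfies
$$h_1(O_j(s))\le N_j\big(\hat h(s)+C_0j\big),\qquad h_2(O_j(s))\le N_j\deg_ws.\tag{13}$$
To prove this, put $W(s)=\bigwedge_{I\in S,\,|I|\le j}s_I$. The degree bound is clear. Since $S$ is closed under decreasing coordinates, Leibniz's rule gives $W(\varphi s)=\varphi^{N_j}W(s)$ for $\varphi\in K^*$.

There are integers $c_Z\ge0$, zero for all but finitely many $Z$, such that a polynomial $\psi$ with $\operatorname{ord}_Z\psi\ge0$ has $\operatorname{ord}_Z\partial^I\psi\ge-c_Z|I|$. For each $Z$, choose $\varphi$ with $\min\operatorname{ord}_Z(\varphi s)=0$. We obtain
$$\min\operatorname{ord}_ZW(s)\ge N_j\big(\min\operatorname{ord}_Zs-c_Zj\big).$$
Summing over $Z$ proves (13).

Let $k_0$ be a finitely generated field of definition for all the data. Let $u$ be a transcendence basis of $k_0(X)/k_0$, and put $s=(u,w)^{[D]}$. Invariance of $\mathcal F$ implies that $\sigma^iO_j(s)$ spans $O_j(\sigma^is)$. For fixed $i$, we have $\hat h(\sigma^is)=O(D)$ and $\deg_w\sigma^is\le D$.

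Apply (13) to $s$ and $\sigma^{2k}s$, then use (12) and (11). This gives
$$h_Y\big(O_j(\sigma^ks)\big)\le N_j\big(B_kD+C_0C_1\varepsilon_k\,j\big).$$
Here $\sigma^ks=y^{[D]}$ for the transcendence basis $y=\sigma^k(u,w)$. The constants $C_0,C_1$ do not depend on $k$, and $\varepsilon_k\to0$. So Theorem 6 applies. $\square$

## 7. Invariant spaces of closed forms

**Proposition 8.** *Let $f$ be hyperbolic, and let $\Gamma$ be a finite group of birational maps of $X$. Let $U\ne0$ be a finite-dimensional $\mathbb C$-space of closed rational $1$-forms, stable under $f^*$ and $\Gamma$. Then there is a dominant rational map $\alpha:X\dashrightarrow G$ to a semi-abelian variety, with irreducible general fibre, such that:*

1. *$U$ consists of pull-backs of translation-invariant forms;*
2. *for each $\tau\in\{f\}\cup\Gamma$, there is an affine map $g_\tau$ with $\alpha\tau=g_\tau\alpha$;*
3. *no eigenvalue of $f^*$ on $U$ is a root of unity.*

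*Proof.* **Step 1: a commutative group.** Let $X^\circ$ be an affine open set on which the forms of $U$ are regular. Since $X^\circ$ is affine, its quasi-Albanese map lifts to the universal vector extension of the quasi-Albanese variety. The invariant forms on this extension represent all of $H^1(X^\circ,\mathbb C)$. So each form in $U$ is the pull-back of an invariant form plus an exact form.

Adding factors $\mathbb G_a$ for the exact terms, we obtain a map $\alpha:X\dashrightarrow G$ to a connected commutative algebraic group, with $U\subset\alpha^*\mathfrak g^*$.

We use the following observation.

> $(*)$ If $\beta$ is a rational map from $X$ to a commutative algebraic group, and an invariant form $\theta$ satisfies $\beta^*\theta=0$, then $\theta$ vanishes on the subgroup generated by the differences $\beta(x)-\beta(x')$.

Indeed, for large $l$ the map $(x_1,\dots,x_{2l})\mapsto\sum(-1)^i\beta(x_i)$ dominates this subgroup, and it pulls $\theta$ back to zero.

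Translate $\alpha$, and replace $G$ by the subgroup generated by differences. By $(*)$, $\alpha^*$ is injective on $\mathfrak g^*$, so we may regard $U$ as a subspace of $\mathfrak g^*$. Divide $G$ by the largest connected algebraic subgroup on which $U$ vanishes. Now $U$ vanishes on no algebraic subgroup of positive dimension.

**Step 2: $\alpha$ is dominant.** Let $G_\tau\subset G\times G$ be generated by the differences of $(\alpha,\alpha\tau)$. Both projections $G_\tau\to G$ are surjective. By $(*)$,
$$\mathrm{pr}_2^*\theta=\mathrm{pr}_1^*(\tau^*\theta)\quad\text{on }G_\tau,\qquad\theta\in U.$$
Hence $U$ vanishes on $\mathrm{pr}_2(\ker\mathrm{pr}_1)$, so $\ker\mathrm{pr}_1$ is finite. Both projections are therefore isogenies.

It follows that $\alpha^*\mathfrak g^*$ is stable under $f^*$. The kernel of $K\otimes\mathfrak g^*\to\Omega_K$ is then an invariant subspace of a constant $\sigma$-module. By Lemma 4 it is defined over $\mathbb C$, so it is zero. Thus $\alpha$ is dominant.

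**Step 3: equivariance.** Let $K_1$ be the algebraic closure of $\mathbb C(G)$ in $K$. An isogeny onto $G$ through which $\alpha$ lifts has degree at most $[K_1:\mathbb C(G)]$. Replace $G$ by the source of such an isogeny of maximal degree, and repeat Step 2. Since $\alpha$ lifts through $\mathrm{pr}_1:G_\tau\to G$, this projection is now an isomorphism. This proves (2). Put $g=g_f$.

**Step 4: $G$ is semi-abelian.** Let $V\subset G$ be the maximal vector subgroup. The iterates of $g$ map cosets of $V$ to cosets of $V$ by affine-linear isomorphisms. So all relative dynamical degrees over $G/V$ equal $1$. By (Q1), $V=0$.

Let $g_0$ be the linear part of $g$. If some $g_0^l$ had eigenvalue $1$, then $g^l$ would act by a translation on the positive-dimensional group $G/(g_0^l-1)G$. All dynamical degrees of a translation equal $1$, which contradicts (Q1). This proves (3).

**Step 5: irreducible fibres.** Let $Y$ be the normalization of $G$ in $K_1$. Since $\sigma K_1\subset K_1$, the map $g$ lifts to a dominant morphism $Y\to Y$. This morphism acts injectively on each finite-dimensional space of logarithmic pluricanonical forms of $Y$.

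These spaces are nonzero, because they contain the powers of the pull-back of the invariant volume form of $G$. The ratios of the members of a basis define an invariant line in a constant $\sigma$-module. By Lemma 4, each space has dimension one.

So $Y$ has logarithmic Kodaira dimension zero. By (Q2), $Y\to G$ is finite étale, hence an isogeny. Maximality gives $K_1=\mathbb C(G)$. $\square$

## 8. Proof of Theorem D

The hypothesis says that $\nabla$ is an equivariant flat connection on a $\sigma$-module $M$. By induction on the rank $\nu$, we may assume that $M$ has no nonzero proper subspace stable under both $\Phi$ and $\nabla$. We show that it then becomes trivial over a finite extension.

Fix a transcendence basis $u$ of $K$, spread out, and invert all primes up to $\nu$. The $p$-curvature at $\mathfrak p$ is
$$\psi=\sum_i\psi_i\otimes d(u_i^p),\qquad\psi_i=(\nabla_{\partial/\partial u_i})^p,$$
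where $d(u_i^p)$ is taken on the Frobenius twist. The $\psi_i$ are commuting horizontal linear endomorphisms, and $\psi$ is independent of the coordinates [Kz, §5]. In particular $\psi$ is compatible with $\Phi$.

Suppose that the set $\Sigma$ of $\mathfrak p$ with $\psi\ne0$ is dense. By horizontality, the characteristic polynomial of $\psi$ is defined over $K_{\mathfrak p}^p$. Transport it to $K_{\mathfrak p}$ by the $p$-th root isomorphism. We obtain a polynomial
$$P_{\mathfrak p}(T)=\prod_{l=1}^\nu(T-\eta_{l,\mathfrak p})\in(\operatorname{Sym}\Omega_{K_{\mathfrak p}})[T]$$
whose coefficients are fixed by $f^*$. The $1$-forms $\eta_{l,\mathfrak p}$ are separable over $K_{\mathfrak p}$, since $p>\nu$. They are closed by (Q3).

By Proposition 5, the $P_{\mathfrak p}$ have a limit $P$ over $K$, fixed by $f^*$. In the ultraproduct of the separable closures, $P=\prod(T-\eta_l)$ with each $\eta_l$ closed. The coordinates of the $\eta_l$ are algebraic over $K$, and generate a finite extension $K'$.

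Extend $\sigma$ to $\overline K$. It permutes the $\eta_l$, so it preserves $K'$. By (Q1), the induced map on a smooth model of $K'$ is hyperbolic. It acts with finite order on the span of the $\eta_l$. Proposition 8(3) forces every $\eta_l$ to vanish.

Thus $P_{\mathfrak p}=T^\nu$ for most $\mathfrak p$, and the $\psi_i$ are commuting nilpotent endomorphisms, not all zero. Their common kernel is a nonzero proper subspace, stable under $\Phi$ and $\nabla$. Its limit contradicts our assumption on $M$.

Hence $\psi=0$ for all $\mathfrak p$ in a dense open set. The horizontal foliation on the total space of $M$ therefore satisfies the hypotheses of Proposition 7. Its general leaves are algebraic. So a general local horizontal section is algebraic, and $M\otimes\overline K$ has a basis of horizontal sections. $\square$

## 9. Proof of Theorem A and Corollary 1

**Proof of Theorem A.** Enlarging $\mathcal F$ creates no first integrals. So we may assume that $\mathcal F$ is maximal among invariant foliations different from $T_X$. Its conormal space $\mathcal N$ is then minimal among nonzero invariant integrable subspaces of $\Omega_K$.

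The foliation is not algebraically integrable. By Theorem B, the set $\Sigma$ of $\mathfrak p$ at which it is not $p$-closed is dense.

**Step 1: no first integrals modulo $p$.** For $\mathfrak p\in\Sigma$, let $\mathcal N'_{\mathfrak p}\subset\mathcal N_{\mathfrak p}$ be spanned by the differentials of the first integrals of $\mathcal F_{\mathfrak p}$. It is invariant and integrable. It is a proper subspace, because a foliation defined by exact forms is $p$-closed.

Its limit exists by Proposition 5, and is zero by minimality. So for most $\mathfrak p$, the field of first integrals of $\mathcal F_{\mathfrak p}$ is $K_{\mathfrak p}^p$.

**Step 2: a connection on $\mathcal N$.** Fix such a $\mathfrak p$. We construct closed forms by an argument of Touzet given in [MP, §4]. The derivations $\partial_i^{p^e}$, for $e\ge0$, commute. Their span is closed under brackets and $p$-th powers, and its field of constants is $K_{\mathfrak p}^p$. By Jacobson's correspondence, they span all derivations of $K_{\mathfrak p}$.

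Choose among them a basis beginning with $\partial_1,\dots,\partial_d$. The dual forms $\theta_1,\dots,\theta_n$ are closed, and $\theta_{d+1},\dots,\theta_n$ form a basis of $\mathcal N_{\mathfrak p}$. Define
$$\nabla_{\mathfrak p}\Big(\sum_{j>d}a_j\theta_j\Big)=\sum_{j>d}da_j\otimes\theta_j .$$
This connection is flat, and its antisymmetrization is the exterior derivative.

Suppose $\sum_{j>d}a_j\theta_j$ is closed. Contracting its differential with the $\partial_i$ shows that the $a_j$ are first integrals, hence $p$-th powers. So every closed form in $\mathcal N_{\mathfrak p}$ is horizontal. In particular the $f^*\theta_j$, for $j>d$, are horizontal, and $\nabla_{\mathfrak p}$ is equivariant.

By Proposition 5 we obtain, in characteristic zero, an equivariant flat connection $\nabla$ on $\mathcal N$ whose antisymmetrization is $d$.

**Step 3: the Lattès factor.** Let $U$ be the $\mathbb C$-space of horizontal sections of $\mathcal N\otimes\overline K$. It is finite-dimensional and consists of closed forms. It is nonzero by Theorem D. It is stable under $\operatorname{Gal}(\overline K/K)$, and under $f^*$ once $\sigma$ is extended to $\overline K$.

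The span of $U$ therefore descends to a nonzero invariant integrable subspace of $\mathcal N$. By minimality, $U$ spans $\mathcal N\otimes\overline K$.

The coordinates of the elements of $U$ generate a finite Galois extension $K'/K$ with $\sigma K'\subset K'$. Let $\Gamma$ be its Galois group and $X'$ a smooth projective model. The induced map on $X'$ is hyperbolic by (Q1). Proposition 8 gives an equivariant map $\alpha:X'\dashrightarrow G$.

The inclusion $\mathbb C(G)^\Gamma\subset K$ defines $\pi:X\dashrightarrow G/\Gamma$. The field $\mathbb C(G)^\Gamma=\mathbb C(G)\cap K$ is $\sigma$-stable and algebraically closed in $K$. So $\pi$ has irreducible general fibre and semi-conjugates $f$ to a Lattès map.

Finally, $U\subset\mathfrak g^*$ defines a linear foliation $\mathcal L$ on $G/\Gamma$. The foliations $\mathcal F$ and $\pi^*\mathcal L$ have the same pull-back to $X'$, so they are equal. $\square$

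**Proof of Corollary 1.** Part (1) is immediate from Theorem A.

For (2), the field $K^{\mathcal F}$ is $\sigma$-stable and has transcendence degree less than $n$, so it equals $\mathbb C$. Theorem A applies, and the hypothesis forces $\dim G=n$. Thus $\pi$ is birational. On $G$, the conormal space of $\mathcal F$ is an invariant subspace of the constant $\sigma$-module $\mathbb C(G)\otimes\mathfrak g^*$. By Lemma 4 the foliation is linear.

A birational map of a threefold with $\lambda_1\ne\lambda_2$ is hyperbolic. An invariant fibration would have a one-dimensional base or one-dimensional fibres, on which the map has degree one. This is excluded by (Q1).

For (3), first note that $f$ has no periodic hypersurface in $\mathbb C^n$. Its equation $P$ would satisfy $P\circ f^l=cP$, contradicting Lemma 4 for $f^l$.

Suppose that $\mathcal F\neq T_X$ is invariant and has no non-constant first integral. Take $K'$ and $U$ as in the proof of Theorem A. Since $\sigma$ is an automorphism of $K$, it is one of $K'$. So $f$ permutes the components of the branch divisor of $K'/K$ in $\mathbb C^n$, and this divisor is empty. Purity and simple connectedness give $K'=K$.

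For the same reason, the forms in $U$ have no poles in $\mathbb C^n$. Their polynomial primitives form a finite-dimensional $\sigma$-stable space strictly containing $\mathbb C$. This contradicts Lemma 4.

An invariant codimension one foliation would therefore have a first integral. Then $f$ would be semi-conjugate to an automorphism of a curve, contradicting (Q1). $\square$

## References

[Bi] T. Bitoun, *On the $p$-supports of a holonomic $\mathcal D$-module*, Invent. Math. 215 (2019); arXiv:1012.4081.

[BM] F. Bogomolov, M. McQuillan, *Rational curves on foliated varieties*, in Foliation Theory in Algebraic Geometry, Springer, 2016.

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

[BH] P. Brändén, J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020).

[Br] M. Brunella, *Minimal models of foliated algebraic surfaces*, Bull. Soc. Math. France 127 (1999).

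[CF] S. Cantat, C. Favre, *Symétries birationnelles des surfaces feuilletées*, J. Reine Angew. Math. 561 (2003).

[CLLPT] D. Cerveau, A. Lins Neto, F. Loray, J. V. Pereira, F. Touzet, *Complex codimension one singular foliations and Godbillon–Vey sequences*, Mosc. Math. J. 7 (2007).

[CC] D. V. Chudnovsky, G. V. Chudnovsky, *Applications of Padé approximations to the Grothendieck conjecture on linear differential equations*, Lecture Notes in Math. 1135 (1985).

[DN] T.-C. Dinh, V.-A. Nguyên, *Comparison of dynamical degrees for semi-conjugate meromorphic maps*, Comment. Math. Helv. 86 (2011).

[Dr] S. Druel, *Codimension one foliations with numerically trivial canonical class on singular spaces*, Duke Math. J. 170 (2021).

[DO] S. Druel, W. Ou, *Codimension one foliations with trivial canonical class on singular spaces II*, arXiv:1912.07727.

[ESBT] T. Ekedahl, N. Shepherd-Barron, R. Taylor, *A conjecture on the existence of compact leaves of algebraic foliations*, preprint, 1999.

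[FP] C. Favre, J. V. Pereira, *Foliations invariant by rational maps*, Math. Z. 268 (2011).

[Ka] Y. Kawamata, *Characterization of abelian varieties*, Compositio Math. 43 (1981). See also O. Fujino, *On quasi-Albanese maps*, preprint, 2015.

[Kz] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

[Li] Y. Liu, *Algebraic integrability of $p$-closed corank one foliations*, arXiv:2611.39254.

[LPRT] F. Lo Bianco, J. V. Pereira, E. Rousseau, F. Touzet, *Rational endomorphisms of codimension one holomorphic foliations*, J. Reine Angew. Math. 789 (2022); arXiv:2007.12541.

[LPT] F. Loray, J. V. Pereira, F. Touzet, *Singular foliations with trivial canonical class*, Invent. Math. 213 (2018).

[MP] W. Mendson, J. V. Pereira, *Codimension one foliations in positive characteristic*, arXiv:2207.08957.

[Xi] J. Xie, *Algebraic dynamics and recursive inequalities*, arXiv:2402.12678.
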